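\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\begin{document}
\title[The Space of Vacuum Black Hole Exteriors]{On the Homotopy Type of the Space of Vacuum Black Hole Exteriors}
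\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Marques, Hirsch--Lesourd and Carlotto--Li have shown that certain spaces of asymptotically flat vacuum initial data in dimension three are path connected, or even contractible. Their deformations require maximality and do not control trapped surfaces in the interior. We determine the homotopy type of the space of all vacuum data, maximal or not, whose boundary is a nondegenerate outermost apparent horizon. In every dimension $n\geq3$, and for every topology of the exterior, it is that of the space of positive scalar curvature metrics on the horizon. In particular, the vacuum data without any outer trapped set form a contractible space. The space of black holes with spherical horizon is contractible for $n=3,4$, and has infinitely many components for $n=8,12,16,\dots$.
\end{abstract}

\maketitle

\section{Introduction}
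Let $M$ be an $n$-manifold with one Euclidean end and compact, possibly empty, boundary $\Sigma$. An initial data set on $M$ is a pair $(g,\sigma)$ of a metric and a symmetric $2$-tensor. Its energy and momentum densities are
\begin{equation}\label{constraints}
\mu=\tfrac12\big(R_g+(\tr_g\sigma)^2-|\sigma|_g^2\big),\qquad J=\dv_g\sigma-d\tr_g\sigma .
\end{equation}
It is \emph{vacuum} if $\mu=0$ and $J=0$, and \emph{maximal} if $\tr_g\sigma=0$. A hypersurface $S$ is \emph{marginally outer trapped} if its null expansion $\theta(S)=H_S+\tr_S\sigma$ vanishes. Using Ricci flow with surgery, Marques proved the following.

\begin{thm}[Marques \cite{Mar}]\label{marques}
The space of asymptotically flat maximal vacuum data on $\R^3$ is path connected.
\end{thm}

Hirsch and Lesourd obtained the counterpart for one black hole.

\begin{thm}[Hirsch--Lesourd \cite{HL}]\label{hl}
The space of asymptotically flat maximal vacuum data on $\R^3\setminus B^3$ with marginally outer trapped, weakly mean convex boundary is path connected.
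\end{thm}

Building on Bamler--Kleiner \cite{BK}, Carlotto and Li \cite{CL} improved this to contractibility and allowed several boundary components. On closed manifolds of dimension at least six, Gicquaud and Gl\"ockle \cite{GG} recently found nontrivial homotopy classes of vacuum data, represented by data of constant mean curvature.

The asymptotically flat results have two limitations. The first is maximality, which is what ties them to positive scalar curvature; the problem of deforming non-maximal data is already raised in \cite{Mar}. The second is that the apparent horizon of a black hole is the \emph{outermost} marginally outer trapped surface. Nothing prevents new horizons from forming along the known paths.

We remove both limitations. Call a data set an \emph{exterior} if $\Sigma$ is a strictly stable marginally outer trapped surface and there is no outer trapped set beyond it; see Definition \ref{exterior}. Write $\cM(M)$ for the space of asymptotically flat vacuum exteriors. Let $\cR^+(\Sigma)$ be the space of positive scalar curvature metrics on $\Sigma$, and let
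\[
\cS(\Sigma)=\{\gamma:\ \lambda_1(-\Delta_\gamma+\tfrac12R_\gamma)>0\}\supset\cR^+(\Sigma).
\]
Both spaces are a point if $\Sigma=\emptyset$. By Galloway--Schoen \cite{GS}, the horizon metric of a vacuum exterior lies in $\cS(\Sigma)$. Our main result says that, up to deformation, this metric determines the black hole.

\begin{thm}\label{main}
Let $n\geq3$, and let $M$ be any connected $n$-manifold with one Euclidean end and compact boundary $\Sigma$. Then
\[
\cM(M)\to\cS(\Sigma),\qquad (g,\sigma)\mapsto g|_{T\Sigma},
\]
is a Serre fibration whose fibres are nonempty and contractible. Moreover, $\cM(M)$ is homotopy equivalent to $\cR^+(\Sigma)$.
\end{thm}

Thus the topology of $M$ away from its boundary plays no role.

\begin{cor}\label{cor1}
\begin{enumerate}[(i)]
\item If $\Sigma=\emptyset$, then $\cM(M)$ is contractible. In particular, a vacuum data set on $\R^n$ without trapped sets can be deformed to the flat one through such data.
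\item If $n=3$ and $\Sigma$ is a union of spheres, then $\cM(M)$ is contractible. In particular, a vacuum exterior on $\R^3\setminus B^3$ can be deformed to Schwarzschild through vacuum data whose boundary remains the outermost horizon.
\item If $n=4$ and $\Sigma$ is orientable with $\cR^+(\Sigma)\neq\emptyset$, then $\cM(M)$ is contractible.
\item The space $\cM(\R^n\setminus B^n)$ is not contractible for any $n\geq7$. It is disconnected if $n\geq9$ and $n\equiv1,2\pmod 8$, and it has infinitely many components if $n\geq8$ and $n\equiv0\pmod4$.
\end{enumerate}
\end{cor}

Modulo diffeomorphisms, black holes in three dimensions have the topology of point particles.

\begin{cor}\label{cor2}
Let $M$ be $\R^3$ minus $N$ open balls with disjoint closures, and let $\mathcal G$ be the group of diffeomorphisms of $M$ that are the identity outside a fixed large ball. The homotopy quotient of $\cM(M)$ by $\mathcal G$ is weakly homotopy equivalent to the configuration space of $N$ unordered points in $\R^3$.
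\end{cor}

To prove Theorem \ref{main} we make $\sigma$ large, where the earlier arguments scale it to zero. We first add dust far out until an expanding shell appears (Lemma \ref{shell}). An expanding region can be joined to the given data, under the dominant energy condition, across any hypersurface of positive null expansion (Lemma \ref{layer}). The absence of trapped sets is exactly what lets this front advance all the way to the horizon (Proposition \ref{peeling}), and behind the front the data can be changed at will. Finally we replace the matter by gravitational waves, and show that these create no trapped sets (Lemma \ref{waves}). Ricci flow is not used, except through \cite{BK} in Corollary \ref{cor1}(iii).

\begin{rk}
As in the usual definition of the apparent horizon, trapping refers to one time orientation. Our paths pass through data with past trapped spheres. This cannot be avoided for general $M$, since excluding horizons of both kinds restricts the topology of $M$ \cite{ADGP}. We do not decide whether it can be avoided on $\R^3\setminus B^3$, nor whether the time-symmetric exteriors are connected among themselves.
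\end{rk}

Hirsch and Lesourd proposed connectedness as a test of the Final State Conjecture. The region expected to settle down is the one outside the apparent horizon, so it is natural to apply the test to $\cM(\R^n\setminus B^n)$. By Corollary \ref{cor1} it is passed for $n=3,4$. For $n=8$ there are infinitely many classes of vacuum black holes with standard topology that cannot approach the Schwarzschild--Tangherlini exterior along any path in $\cM$. Before such a black hole can settle down to that solution, its apparent horizon has to jump or degenerate.

\section{Definitions and Conventions}

Throughout, $M$ is connected, $n\geq3$, and the complement of a compact subset of $M$ is identified with the complement of a ball in $\R^n$. Fix a metric $g_E$ and a smooth function $r\geq1$ on $M$ which far out are the Euclidean metric and $|x|$. Fix a smooth defining function $\rho\geq 0$ of $\Sigma$ that equals $1$ outside a collar. If $\Sigma=\emptyset$, then $\rho\equiv1$ and all conditions at $\Sigma$ are vacuous.

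Fix $p>n$ and $0<q<n-2$. The space $W^{k,p}_{-q}$ has the norm $\sum_{j\leq k}\|r^{q+j-n/p}\nabla^ju\|_{L^p}$, taken with respect to $g_E$. For $k\geq2$ put
\[
\cX^k=W^{k,p}_{-q}\times W^{k-1,p}_{-q-1},\qquad \cY^k=W^{k-2,p}_{-q-2}\times W^{k-1-1/p,\,p}(\Sigma).
\]
Let $\cD$ be the set of data $z=(g,\sigma)$ with $z-(g_E,0)\in\bigcap_k\cX^k$, in the Fr\'echet topology. We write
\[
\Phi(z)=(\mu,J),\qquad \Psi(z)=(\Phi(z),\theta(\Sigma)),\qquad \cD_0=\{z\in\cD:\theta(\Sigma)=0\},
\]
where the normal $\nu$ of $\Sigma$ points into $M$. The map $\Psi$ is smooth from $\cX^k$ to $\cY^k$. A \emph{family} always depends continuously, in the smooth topology, on a parameter $y$ in a compact metric space $Y$.

The operator $\Phi$ is affine in $(\partial^2g,\partial\sigma)$, with leading coefficients that depend only on $g$. Its symbol is
\begin{equation}\label{symbol}
\mathfrak s_\xi(h,w)=\big(\tfrac12(h(\xi,\xi)-|\xi|^2\tr h),\ w(\xi,\cdot)-(\tr w)\xi\big).
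\end{equation}
For $\xi\neq0$ this is onto, so it has a right inverse depending smoothly on $g$ and $\xi$.

Where $d\phi\neq0$, the null expansion of the level sets of a function $\phi$ is
\[
\theta[\phi]=\theta_z[\phi]=\dv_g\nu_\phi+\tr_g\sigma-\sigma(\nu_\phi,\nu_\phi),\qquad \nu_\phi=\nabla\phi/|\nabla\phi| .
\]
For $z\in\cD_0$, let $\mathcal L\psi$ be the variation of $\theta(\Sigma)$ in the direction $\psi\nu$. The boundary is \emph{strictly stable} if $\mathcal L\psi>0$ for some $\psi>0$. Equivalently, the principal eigenvalue of $\mathcal L$ is positive on each component \cite{AMS}. This condition is open in $C^2\times C^1$.

Horizons may be singular in high dimensions, so we define trapping by barriers, as White \cite{Wh} does for mean curvature bounds.

\begin{defn}\label{exterior}
\begin{enumerate}[(i)]
\item A compact set $A$ with $\Sigma\subset A\subset M$ is \emph{trapped} if $\theta[\phi](x)\leq0$ whenever $x\in A\setminus\Sigma$, $\phi$ is smooth near $x$ with $d\phi(x)\neq0$, and $\phi|_A$ has a local maximum at $x$.
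\item $\cE\subset\cD_0$ is the set of data for which $\Sigma$ is strictly stable and is the only trapped set. Its elements are the \emph{exteriors}.
\item $\cM(M)=\{z\in\cE:\Phi(z)=0\}$.
\end{enumerate}
\end{defn}

This is the nondegenerate version of the classical notion. Call a closed hypersurface $S$ \emph{enclosing} if it bounds, on one side, an open neighborhood $O\subset M\setminus\Sigma$ of infinity, and orient it into $O$. Call $\Sigma$ \emph{outermost} if no other enclosing hypersurface has $\theta\leq0$. If $\theta(S)\leq0$ then $M\setminus O$ is trapped, so the boundary of an exterior is outermost in every dimension. The following converse is proved at the end of the paper and is not used elsewhere.

\begin{prop}\label{classical}
For $3\leq n\leq7$, the set $\cE$ is the interior in $\cD_0$ of the set of data for which $\Sigma$ is outermost.
\end{prop}

We record two barriers.
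\begin{enumerate}
\item[(B1)] If $\theta[r]>0$ on $\{r\geq r_0\}$, then every trapped set lies in $\{r<r_0\}$.
\item[(B2)] For a family in $\cD_0$ with strictly stable boundary, there are a family of defining functions $\rho_y$ and a number $\rho_0>0$ such that $\{\rho_y\leq\rho_0\}$ is a collar and $\theta[\rho_y]>0$ on $\{0<\rho_y\leq\rho_0\}$. Every trapped set other than $\Sigma$ then meets $\{\rho_y>\rho_0\}$.
\end{enumerate}
For (B2), use a partition of unity on $Y$ to find a family $\psi_y>0$ with $\mathcal L\psi_y>0$. Take $\rho_y=e^{u_y}\rho$ with $|\nabla\rho_y|=1/\psi_y$ on $\Sigma$. Then $\theta[\rho_y]$ vanishes on $\Sigma$ and has positive normal derivative. The claims about trapped sets follow by maximizing $r$ and $\rho_y$ over them.

\section{The Conformal Argument and the Horizon Metric}

The proofs of Theorems \ref{marques} and \ref{hl} have three stages.
\begin{enumerate}
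\item Maximality gives $R_g=|\sigma|^2\geq0$, so $\sigma$ can be scaled to zero and the constraints restored by a conformal factor.
\item The resulting metric is conformally compactified.
\item The compact metric is deformed by Ricci flow and blown up again.
\end{enumerate}
Without maximality $R_g$ has no sign and (1) fails. None of the three stages keeps track of trapped surfaces. In fact the outermost condition brings in an invariant, the horizon metric, which we now describe.

Let $z\in\cD_0$ with $\Phi(z)=0$ on $\Sigma$. Put $\gamma=g|_{T\Sigma}$, $\chi=\mathrm{II}_\Sigma+\sigma|_{T\Sigma}$ and $X=\sigma(\nu,\cdot)|_{T\Sigma}$, so that $\tr_\gamma\chi=\theta(\Sigma)=0$. The formula for $\mathcal L$ in \cite{AMS,GS} reads
\begin{equation}\label{stab}
e^{-f}\mathcal Le^f=\tfrac12R_\gamma-\tfrac12|\chi|^2+\dv_\gamma(X-df)-|X-df|^2 .
\end{equation}
Call $(\gamma,\chi,X)$ \emph{stable} if the right side is positive for some $f$.

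\begin{lem}[cf.\ \cite{GS}]\label{convex}
The triple $(\gamma,0,0)$ is stable if $\gamma\in\cS(\Sigma)$. If $(\gamma,\chi,X)$ is stable, then $\gamma\in\cS(\Sigma)$ and $(\gamma,t\chi,tX)$ is stable for $0\leq t\leq1$.
\end{lem}
\begin{proof}
For the first claim, let $e^f$ be a first eigenfunction on each component. For the second, multiply \eqref{stab} by $u^2$ and use $\int u^2(\dv V-|V|^2)\leq\int|du|^2$ to get $\gamma\in\cS(\Sigma)$. Finally, the right side of \eqref{stab} is concave in $(\chi,X,f)$.
\end{proof}

The space $\cS(\Sigma)$ has been studied in \cite{MS,LM}. The next proof uses the conformal change from \cite{GS}.

\begin{lem}\label{spectral}
The inclusion $\cR^+(\Sigma)\subset\cS(\Sigma)$ is a homotopy equivalence.
\end{lem}
\begin{proof}
For $\gamma\in\cS(\Sigma)$, let $e^f$ be the $L^2$-normalized first eigenfunction on each component. It depends continuously on $\gamma$, and $\frac12R_\gamma-\Delta f-|df|^2>0$. Put $\gamma_t=e^{2tf/(n-2)}\gamma$, $\psi_t=e^{(1-t)f}$ and $c=\frac{n-3}{n-2}$. Then
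\begin{align*}
e^{\frac{2tf}{n-2}}\,\tfrac12R_{\gamma_t}&=\tfrac12R_\gamma-t\Delta f-\tfrac c2t^2|df|^2,\\
e^{\frac{2tf}{n-2}}\big(\tfrac12R_{\gamma_t}-\psi_t^{-1}\Delta_{\gamma_t}\psi_t\big)&=\tfrac12R_\gamma-\Delta f-\big(\tfrac c2t^2+ct(1-t)+(1-t)^2\big)|df|^2 .
\end{align*}
The last coefficient is at most $1$ for $t\in[0,1]$, so $\gamma_t\in\cS(\Sigma)$. By the first line, $\gamma_1\in\cR^+(\Sigma)$, and the homotopy preserves $\cR^+(\Sigma)$.
\end{proof}

\section{Proof}
The proof of Theorem \ref{main} has four ingredients.
\begin{enumerate}
\item \textbf{Perturbation.} The exteriors form an open set, and small changes of $(\mu,J)$ can be prescribed while fixing the horizon metric.
\item \textbf{Expansion.} We create an expanding shell, and a front across which expanding data are attached to given data.
\item \textbf{Peeling.} We move the front from the shell to the horizon.
\item \textbf{Oscillation.} We remove matter without leaving $\cE$.
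\end{enumerate}

\subsection{Perturbation}

\begin{lem}\label{open}
Let $z\in\cE$ and $z_j\in\cD_0$. Suppose that $z_j\to z$ in $\cX^3$ outside a compact subset of $M\setminus\Sigma$. Suppose also that whenever $x\notin\Sigma$ and $\theta_z[\phi](x)>0$, there are a neighborhood of $x$ and smooth functions $\phi_j\to\phi$ in $C^1$ with $\theta_{z_j}[\phi_j]>0$ on it for large $j$. Then $z_j\in\cE$ for large $j$. In particular, $\cE$ is open in $\cD_0$ for the $\cX^3$ topology.
\end{lem}
\begin{proof}
For large $j$ the boundary is strictly stable for $z_j$. The barriers (B1) and (B2) of $z$ also serve for $z_j$; for (B2), note that $\theta_{z_j}[\rho_y]$ vanishes on $\Sigma$ and converges in $C^1$ near $\Sigma$. Suppose that $A_j\neq\Sigma$ is trapped for $z_j$ along a subsequence. By (B1) and (B2), a further subsequence has a compact Hausdorff limit $A\supsetneq\Sigma$.

Since $A$ is not trapped for $z$, some $\phi$ with $\theta_z[\phi](x)>0$ has a local maximum on $A$ at a point $x\notin\Sigma$. Subtracting a quartic term makes the maximum strict. Then $\phi_j$ has a local maximum on $A_j$ at a point $x_j\to x$, which is a contradiction. For the last claim take $\phi_j=\phi$.
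\end{proof}

The next lemma is a version for families, with fixed boundary metric, of the surjectivity results of Corvino--Schoen \cite{CS} and Lee--Lesourd--Unger \cite{LLU}. For a function $u$ and a vector field $V$ put
\[
\iota_y(u,V)=\big(2ug_y,\ L_Vg_y-\tfrac1{n-1}(\dv_{g_y}V)g_y\big).
\]

\begin{lem}\label{inverse}
For a family $z_y$ in $\cD$ there are right inverses $P_y:\cY^k\to\cX^k$ of $D\Psi_{z_y}$, the same for $k=2,3$ and norm continuous in $y$, of the form $P_yf=\iota_y(u,V)+\zeta$. Here $u$ and the tangential part of $V$ vanish on $\Sigma$, and $\zeta$ lies in a fixed finite dimensional space $Z$ of smooth compactly supported pairs $(h,w)$ with $h=0$ on $\Sigma$.
\end{lem}
\begin{proof}
To leading order $D\Phi\circ\iota_y$ is $(-(n-1)\Delta u,\Delta V)$, and the linearization of $\theta(\Sigma)$ is $(n-1)\partial_\nu u+\dv_\Sigma V-\langle\nabla_\nu V,\nu\rangle$. Given the Dirichlet conditions on $u$ and $V^\top$, this is a Neumann condition on $\langle V,\nu\rangle$. The boundary problem is therefore elliptic, and it is Fredholm because $0<q<n-2$; compare \cite{Max,LLU}.

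We claim that $D\Psi$ maps the smooth compactly supported pairs with $h|_\Sigma=0$ to a dense subspace of $\cY^2$. Let $(\Xi,\beta)$ annihilate the image, where $\Xi\in L^{p'}_{q+2-n}$ and $\beta$ is the boundary component. Then $D\Phi^*\Xi=0$ in the interior. These are the Killing initial data equations. After differentiating the first order equation once, they express all second derivatives of $\Xi$ through lower ones, with
\[
|\nabla^2\Xi|\leq Cr^{-q}\big(r^{-1}|\nabla\Xi|+r^{-2}|\Xi|\big).
\]
By interior estimates on annuli, $\Xi$ is smooth and $I(R)=\sup_{r\geq R}r^{n-2-q}(|\Xi|+r|\nabla\Xi|)$ is finite. Integrating twice from infinity gives $I(R)\leq CR^{-q}I(R)$, so $\Xi=0$ far out. Gronwall's inequality along curves gives $\Xi\equiv0$. Since $\tr_\Sigma w$ is arbitrary, $\beta=0$ as well.

Hence, for a suitable $Z$, the Fredholm operator
\[
(u,V,\zeta)\mapsto\big(D\Psi_{z_y}(\iota_y(u,V)+\zeta),\ u|_\Sigma,\ g_y(V,\cdot)|_{T\Sigma}\big)
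\]
is onto. Surjectivity is open and $Y$ is compact, so one $Z$ works for all $y$. Locally in $y$, adjoining finitely many linear functionals makes the operator an isomorphism for $k=2$, and by regularity for $k=3$. Patch the resulting right inverses with a partition of unity on $Y$.
\end{proof}

\begin{rk}[Regularity]\label{regularity}
Suppose $z\in\cD$, $f\in\cY^2$, the metric of $z+P_yf$ is $C^0$-close to $g_y$, and $\Psi(z+P_yf)\in\bigcap_k\cY^k$. With $\zeta$ regarded as given, this is a quasilinear boundary problem for $(u,V)$. Its leading coefficients depend on the unknowns only through the metric. They are close to the linear ones above, so the problem is elliptic. If $(u,V)\in W^{k,p}_{-q}$, the lower order terms lie in $\cY^{k+1}$ because $p>n$. The $L^p$ estimates, rescaled to dyadic annuli in the end, then give $(u,V)\in W^{k+1,p}_{-q}$.

Thus $z+P_yf\in\cD$, with bounds in every $\cX^k$, and these estimates can be localized. By interpolation, if $z$ and $\Psi(z+P_yf)$ run through families and $f$ is continuous in $\cY^2$, then $z+P_yf$ is a family in $\cD$.
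\end{rk}

The inverse function theorem for $f\mapsto\Psi(z_y+P_yf)$ on $\cY^3$ now gives the following.

\begin{lem}\label{correct}
Let $z_y$ be a family in $\cD_0$. There are $\epsilon,C>0$ with the following property. For every family $T_y$ in $\bigcap_kW^{k,p}_{-q-2}$ with $\|T_y\|_{W^{1,p}_{-q-2}}<\epsilon$, there is a family $z'_y$ in $\cD_0$ with the same boundary metrics such that
\[
\Phi(z'_y)=\Phi(z_y)+T_y,\qquad \|z'_y-z_y\|_{\cX^3}\leq C\|T_y\|_{W^{1,p}_{-q-2}} .
\]
\end{lem}

\subsection{Expansion}
We first superpose a large cloud of Lema\^itre--Tolman--Bondi dust.

\begin{lem}\label{shell}
Let $z_y$ be a family in $\cD$ with $|\Phi(z_y)|\leq Cr^{-2-2q}$. Let $Y'\subset Y$ be a closed set over which $z_y\in\cE$, $J=0$, and $\mu>0$ on $M\setminus\Sigma$. Then there are a large $R$ and a family $z_{y,t}$, $t\in[0,1]$, equal to $z_y$ for $t=0$ and near $\Sigma$, such that:
\begin{enumerate}[(i)]
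\item for $y\in Y'$ and all $t$, we have $z_{y,t}\in\cE$ and $\mu>2|J|$ on $M\setminus\Sigma$;
\item for all $y$, the data $z_{y,1}$ satisfy $\mu>2|J|$ on $\{r\geq R\}$ and
\begin{equation}\label{shellcond}
\theta[r]>0\text{ on }\{r\geq R\},\qquad \theta[-r]>0,\ \tr\sigma>0\text{ on }\{R\leq r\leq2R\}.
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
Fix $q<q'<\min(2q,n-2)$. Let $U(r)=U_0(r/R)^2(1+(r/R)^2)^{-1-q'/2}$, with the constant $U_0$ chosen so that $U>1$ on $[R,2R]$. Then $(r^{n-2}U)'\geq(n-2-q')r^{n-3}U$. Choose a smooth $f\geq0$ on $[0,\infty)$ with $f(s)^2\leq s$, $f=0$ near $0$, and $f(s)=\sqrt s$ for $s\geq\frac12$. Put $v=f(tU)$ and $F=(1+v^2-tU)^{1/2}\in[2^{-1/2},1]$, and consider
\[
Z_t=\big(F^{-2}dr^2+r^2g_{S^{n-1}},\ v'F^{-2}dr^2+rv\,g_{S^{n-1}}\big).
\]
For these data a direct computation gives $J=0$ and
\[
\mu=\frac{(n-1)t\,(r^{n-2}U)'}{2r^{n-1}}\geq\frac{ctU}{r^2},\qquad
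\theta[\pm r]=\frac{(n-1)(v\pm F)}r,\qquad \tr\sigma=\frac{(r^{n-1}v)'}{r^{n-1}} .
\]
Write $Z_t=(g_E,0)+\zeta_t$ with $\zeta_t=(h,w)$. Then $h\geq0$ and $r^j|\partial^jh|+r^{j+1}|\partial^jw|\leq C_jtU$, uniformly in $R$.

Let $z_{y,t}=z_y+\eta\zeta_t$, where the cutoff $\eta$ is $0$ for $r\leq r_1$ and $1$ for $r\geq2r_1$. On $\{r\geq2r_1\}$, Taylor's formula gives
\[
|\Phi(z_{y,t})-\Phi(z_y)-\Phi(Z_t)|\leq Cr^{-q}\,tU/r^2 ,
\]
while $\theta[\pm r]$ and $\tr\sigma$ differ from those of $Z_t$ by at most $Cr^{-1-q}$. Here $C$ is independent of $R$ and of large $r_1$. Fix $r_1$ so large that $\theta_{z_y}[r]>0$ on $\{r\geq r_1\}$, and so that on $\{r\geq2r_1\}$ the new data have $\theta[r]>0$ and, for $y\in Y'$, $\mu>2|J|$. On $\{r_1\leq r\leq2r_1\}$ the perturbation is $O(R^{-2})$, so the same inequalities hold there for large $R$. By (B1), a trapped set of $z_{y,t}$ lies in $\{r<r_1\}$, where nothing has changed. This proves (i).

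On $\{r\geq R\}$ we have $r^{-2q}\leq CR^{-2q}U$, so for $t=1$ and large $R$ the dust also dominates $\Phi(z_y)$. For $t=1$ and $R\leq r\leq2R$ we have $F=1$ and $v=\sqrt U>1$, and $(r^{n-1}v)'>0$. This proves (ii).
\end{proof}

Adding a large constant multiple of $g$ to $\sigma$ produces the dominant energy condition on any compact set; expanding data are used in this way in \cite{Witt,Gl}. The issue is to switch this term on across a hypersurface. We do so in a thin layer, in the spirit of the smoothing of corners in \cite{Miao,JW}, and in such a way that no positive null expansion is lost.

\begin{defn}
Write $z'\succeq z$ if the two data sets agree outside a compact subset of $M\setminus\Sigma$ (a fixed one, for families) and, at each point, $\tr_g\sigma>0$ implies $\tr_{g'}\sigma'>0$, and $\theta_z[\phi]>0$ implies $\theta_{z'}[\phi]>0$ for every $\phi$.

Call $z$ \emph{$L$-expanding} on a set if at each of its points $\tr\sigma>0$, and $\theta[\phi]>0$ for every $\phi$ with $d\phi\neq0$ and $|\nabla^2\phi|\leq L|d\phi|$ there. The Hessian and the norms are those of $g_E$.
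\end{defn}

Passing from $z$ to $z'\succeq z$ preserves both membership in $\cE$ and the property of being $L$-expanding on a set.

\begin{lem}\label{layer}
Let $z_y$ be a family in $\cD$. Let $\phi_y$ be a family of functions with regular value $0$, such that the domains $G_y=\{\phi_y\geq0\}$ lie in a compact subset of $M\setminus\Sigma$. Let $\tau:Y\to[0,1]$ be continuous, and let $Y_1$ and $Y_2$ be the closures of $\{\tau>0\}$ and $\{0<\tau<1\}$. Assume:
\begin{enumerate}[(a)]
\item for $y\in Y_1$, we have $\theta[\phi_y]>0$ and $\mu>|J|$ on $\partial G_y$;
\item for $y\in Y_2$, we have $\theta[-\phi_y]>0$ on $\partial G_y$, and $\tr\sigma>0$ and $\mu>|J|$ on $G_y$.
\end{enumerate}
Then for every $L$ there is a family $z'_y\succeq z_y$ that satisfies $\mu'>|J'|$ wherever $\mu>|J|$. If $\tau(y)=0$, then $z'_y=z_y$. If $\tau(y)=1$, then $z'_y$ is $L$-expanding and satisfies $\mu'>|J'|$ on $G_y$.
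\end{lem}
\begin{proof}
Put $m=n-1$. We only change the data for $y\in Y_1$. Note that $\tau=1$ on $Y_1\setminus Y_2$. Let $s$ be the signed $g_y$-distance to $\partial G_y$, positive inside $G_y$. Let $H$ be the mean curvature of its level sets and $T$ the trace of $\sigma$ along them, so that $\theta^\pm:=\theta[\pm s]=T\pm H$. By compactness there are $\epsilon_0,\theta_0,\Theta>0$ such that on $\{|s|\leq\epsilon_0\}$ the function $s$ is smooth and
\begin{gather*}
\mu>|J|,\quad\theta^+\geq m\theta_0,\quad\theta^-\geq-m\Theta\qquad(y\in Y_1),\\
\theta^-\geq m\theta_0,\quad\tr\sigma>0\qquad(y\in Y_2).
\end{gather*}

We use the ansatz
\[
g'=e^{2\omega}g,\qquad\sigma'=e^\omega K,\qquad K=\sigma+\lambda g+\kappa\,ds^2,
\]
where $\omega,\lambda,\kappa$ are functions of $s$. The conformal transformation laws give
\begin{align}
e^{2\omega}\mu'&=\tfrac12\big(R_g+(\tr K)^2-|K|^2\big)-m\Delta\omega-\tfrac12m(m-1)|d\omega|^2,\label{mu}\\
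e^\omega J'&=\dv K-d\tr K+mK(\nabla\omega,\cdot),\label{J}\\
e^\omega\theta_{z'}[\phi]&=\theta_z[\phi]+m\big(\lambda+d\omega(\nu_\phi)\big)+\kappa\big(1-ds(\nu_\phi)^2\big),\label{theta}
\end{align}
and $e^\omega\tr_{g'}\sigma'=\tr\sigma+n\lambda+\kappa$.

Fix a smooth function $b_0(t)$ that is $0$ for $t\leq-1$ and $1$ for $t\geq0$, with $b_0'>0$ in between. For a large constant $\Lambda$ define the profiles
\[
b=\Lambda b_0,\qquad a=\Lambda\,\frac{e^{b/(4\Theta)}-1}{e^{\Lambda/(4\Theta)}-1},\qquad c=\frac{b'}{2\Theta}.
\]
If $\Lambda/(e^{\Lambda/(4\Theta)}-1)\leq\theta_0$, then
\begin{equation}\label{profile}
a'\leq\tfrac12c\,(a+\theta_0).
\end{equation}
Let $\tau_1=\min(2\tau,1)$ and $\tau_2=\max(2\tau-1,0)$, so that $\tau_1\tau_2=\tau_2\leq\tau_1$. For $0<\epsilon<\epsilon_0$ and $t=s/\epsilon$, set
\[
\lambda+\partial_s\omega=\tau_2a(t),\qquad\lambda-\partial_s\omega=\tau_2b(t),\qquad\kappa=\epsilon^{-1}\tau_1c(t),
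\]
with $\omega=0$ for $s\leq-\epsilon$. These functions vanish for $s\leq-\epsilon$ and when $\tau=0$. On $G_y$ we have $\kappa=0$ and $\lambda=\tau_2\Lambda$, and $\omega$ is constant. Since $\lambda\geq|d\omega|$ and $\kappa\geq0$, we get $z'_y\succeq z_y$ from \eqref{theta}.

Put $B(\lambda)=\mu-|J|+m\lambda\tr\sigma+\frac12nm\lambda^2$. On $G_y$ we have $e^{2\omega}(\mu'-|J'|_{g'})=B(\tau_2\Lambda)$. Fix $\Lambda$ so large that \eqref{profile} holds, that $B(\Lambda)>0$ on $\{s\geq-\epsilon_0\}$, and that $z_y'$ is $L$-expanding on $G_y$ when $\tau=1$. The last condition is independent of $\epsilon$, by \eqref{theta}. Together with (b), this gives $B(\tau_2\Lambda)>0$ on $\{s\geq-\epsilon_0\}$ for all $y\in Y_1$.

It remains to treat the layer $-1\leq t\leq0$. There \eqref{mu} and \eqref{J} become
\begin{align*}
e^{2\omega}\mu'&=\mu_1+\mu+m\lambda\tr\sigma+\tfrac12nm\lambda^2+O(|\partial_s\omega|),&\mu_1&=\kappa(T+m\lambda)-m\partial_s^2\omega,\\
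e^\omega J'&=j_1\,ds+J+O(|\partial_s\omega|),&j_1&=\kappa(H+m\partial_s\omega)-m\partial_s\lambda,
\end{align*}
with error constants independent of $\epsilon$. The two null combinations of the singular terms are
\begin{align*}
\epsilon(\mu_1+j_1)&=\tau_1c\,\theta^++m\tau_2(ca-a'),\\
\epsilon(\mu_1-j_1)&=\tau_1c\,\theta^-+m\tau_2(cb+b').
\end{align*}
By \eqref{profile}, the first is at least $\frac12m\theta_0\tau_1c$. The second is at least $m\theta_0\tau_1c$ if $y\in Y_2$. If $\tau=1$, it is at least $m\Theta c$, because $b'=2\Theta c$. So there are $c_1,C>0$, independent of $\epsilon$, with
\[
e^{2\omega}(\mu'-|J'|_{g'})\geq\epsilon^{-1}c_1\tau_1c(t)+\big[B(\lambda)-C|\partial_s\omega|\big].
\]
Regard $\tau_1c$ and the bracket as continuous functions of independent variables $(y,x,t)$, on the compact set where $y\in Y_1$, $|s(x)|\leq\epsilon_0$ and $-1\leq t\leq0$. They do not involve $\epsilon$. If $\tau_1c=0$, then $\tau=0$ or $t\in\{-1,0\}$. In these cases $\partial_s\omega=0$ and $\lambda\in\{0,\tau_2\Lambda\}$, so the bracket is positive. Hence the right side is positive everywhere once $\epsilon$ is small.
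\end{proof}

\subsection{Peeling}
In general one cannot expect a foliation of an exterior by hypersurfaces with $\theta>0$. We use instead a finite sequence of small caps, removed one at a time, much as in Grauert's bump method in complex analysis.

Fix a large $R$, and put $\Omega=\{r<2R\}\setminus\Sigma$ and $A_0=\{r\leq R\}$. A \emph{cut} of a compact set $A\subset A_0$, for the data $z$, is a smooth function $\phi$ on $M$ such that
\begin{itemize}
\item $\{\phi\geq0\}$ is a compact subset of $\Omega$, and $d\phi\neq0$ on $\{0\leq\phi\leq1\}$;
\item $\phi<1$ on $A$, and $\theta_z[\phi]>0$ on $A\cap\{\phi\geq0\}$.
\end{itemize}
Its \emph{result} is $A\cap\{\phi\leq0\}$. A cut of $A$ remains one for all data near $z$.

\begin{lem}\label{cuts}
Let $z\in\cE$, and let $C\subset M\setminus\Sigma$ be compact. There are $\phi_1,\dots,\phi_k$ and $A_1,\dots,A_k$ such that $\phi_i$ is a cut of $A_{i-1}$ with result $A_i$, and $A_k\cap C=\emptyset$.
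\end{lem}
\begin{proof}
Let $\mathcal A$ be the collection of sets obtained from $A_0$ by finitely many cuts. A cut of a set is a cut of each of its compact subsets. Performing one sequence of cuts after another therefore shows that $\mathcal A$ is closed under finite intersections. Let $A_\infty=\bigcap\mathcal A\supset\Sigma$. A compact set that misses $A_\infty$ misses a member of $\mathcal A$, so it suffices to show that $A_\infty=\Sigma$.

Otherwise $A_\infty$ is not trapped. Then some $\phi$ with $\theta[\phi](x)>0$ has a strict local maximum on $A_\infty$ at a point $x\in\Omega$. Take coordinates centered at $x$ with $x^n=\phi-\phi(x)$. Choose a small smooth compact convex body $G\subset\{x^n\geq0\}$ whose boundary contains a neighborhood of $0$ in $\{x^n=0\}$. Then $G\cap A_\infty=\{x\}$.

Let $\psi$ be a smooth function on $M$ that is positive inside $G$, negative outside $G$, equal to the signed coordinate distance near $\partial G$, and constant outside a compact subset of $\Omega$. Near $x$ we have $\psi=x^n$. For small $\delta>0$ the function $\tilde\phi=\frac12+\psi/\delta$ is a cut of $A_\infty$, since $A_\infty\cap\{\tilde\phi\geq0\}$ shrinks to $x$ as $\delta\to0$. In other words, $A_\infty$ misses the compact set
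\[
\{\tilde\phi\geq1\}\cup\{0\leq\tilde\phi\leq1,\ \theta[\tilde\phi]\leq0\}.
\]
So does some $A\in\mathcal A$. Then $\tilde\phi$ is a cut of $A$, and its result is a member of $\mathcal A$ that omits $x$. This contradicts $x\in A_\infty$.
\end{proof}

The cuts need not depend continuously on the data. This does no harm, because Lemma \ref{layer} never spoils a cut, so different sequences of cuts can be superposed.

\begin{prop}\label{peeling}
Let $z_y$ be a family in $\cE$ that satisfies \eqref{shellcond} and has $\mu>|J|$ on $M\setminus\Sigma$. Let $C\subset\{r\leq2R\}\setminus\Sigma$ be compact, and let $L>0$. There is a family $z_{y,t}\succeq z_y$, $t\in[0,1]$, with $\mu>|J|$ on $M\setminus\Sigma$, such that $z_{y,0}=z_y$ and $z_{y,1}$ is $L$-expanding on $C$.
\end{prop}
\begin{proof}
Cover $Y$ by finitely many open sets $Y^\alpha$, on each of which a single sequence $\phi^\alpha_i,A^\alpha_i$, $1\leq i\leq k_\alpha$, satisfies Lemma \ref{cuts}. Choose continuous $\eta_\alpha:Y\to[0,1]$, supported in $Y^\alpha$, with $\max_\alpha\eta_\alpha\equiv1$. Increase $L$ so that $|\nabla^2\phi^\alpha_i|\leq L|d\phi^\alpha_i|$ on $\{0\leq\phi^\alpha_i\leq1\}$ for all $\alpha$ and $i$. Write $[u]=\min(\max(u,0),1)$.

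We start from the family $z_{y,t}=z_y$ over $Y\times[0,1]$ and apply Lemma \ref{layer} finitely many times. The inequality $\mu>|J|$ on $M\setminus\Sigma$ persists throughout. First use the domain $G_0=\{R\leq r\leq2R\}$ and $\tau=[2t]$. Hypotheses (a) and (b) follow from \eqref{shellcond}. From now on the data are $L$-expanding on $G_0$ for $t\geq\frac12$.

Next go through the pairs $(\alpha,i)$ in lexicographic order. Put
\[
u^\alpha_i(y,t)=2k_\alpha\,\eta_\alpha(y)\,[2t-1]-2(i-1),
\]
and apply Lemma \ref{layer} to the current family with
\[
\tau=[u^\alpha_i],\qquad G_{y,t}=\{\phi^\alpha_i\geq[2-u^\alpha_i]\}.
\]
Thus the front is created on $\{\phi_i^\alpha=1\}$ while $0\leq u^\alpha_i\leq1$, and moves to $\{\phi_i^\alpha=0\}$ while $1\leq u^\alpha_i\leq2$.

We check the hypotheses. On the closure of $\{\tau>0\}$ we have $y\in Y^\alpha$, $t\geq\frac12$, and $u^\alpha_j\geq2$ for $j<i$. By the previous steps, the data are $L$-expanding on
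\[
G_0\cup\bigcup_{j<i}\{\phi^\alpha_j\geq0\}\ \supset\ \Omega\setminus A^\alpha_{i-1}.
\]
So $\theta[\phi^\alpha_i]>0$ on $\partial G_{y,t}\setminus A^\alpha_{i-1}$. The same holds on $\partial G_{y,t}\cap A^\alpha_{i-1}$, because $\phi^\alpha_i$ is a cut for $z_y$ and the current data are $\succeq z_y$. This is (a). On the closure of $\{0<\tau<1\}$ we have $G_{y,t}=\{\phi^\alpha_i\geq1\}\subset\Omega\setminus A^\alpha_{i-1}$, which gives (b).

At $t=0$ nothing is changed. At $t=1$, choose $\alpha$ with $\eta_\alpha(y)=1$. Then $u^\alpha_i\geq2$ for all $i$, so $z_{y,1}$ is $L$-expanding on $G_0\cup(\Omega\setminus A^\alpha_{k_\alpha})\supset C$.
\end{proof}

\subsection{Oscillation}
That high-frequency gravitational waves act as matter is a classical idea; see Burnett \cite{Bur} and, for the constraints, Touati \cite{Tou}. We add circularly polarized waves one at a time, as Nash \cite{Nash} does with his spirals. The waves change null expansions by an amount of order one, so we also have to show that they produce no trapped sets.

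\begin{lem}\label{waves}
Let $z_y$ be a family in $\cE$. Let $x^1,\dots,x^n$ be coordinates on an open subset of $M\setminus\Sigma$, and put $\xi=dx^n$. Let $a_y$ be a family of functions supported in a compact subset $K$ of the chart, with $|\xi|_{g_y}<1$ on the support of $(y,x)\mapsto a_y(x)$. Then there is a family $z'_y$ in $\cE$ with the same boundary metrics and
\[
\Phi(z'_y)=\Phi(z_y)-a_y^2\,(1,\xi).
\]
We have $z'_y=z_y$ whenever $a_y\equiv0$, and $g'_y$ can be taken arbitrarily close to $g_y$ in $C^0$.
\end{lem}
\begin{proof}
\emph{The approximate solution.} Let $z=(g,\sigma)$ be close to $z_y$ in $\cX^2$. Apply the Gram--Schmidt process for $g$ to $\xi,dx^1,dx^2$ to obtain orthonormal covectors $e_1,e_2$ orthogonal to $\xi$. Put
\[
\Pi(\vartheta)=\cos\vartheta\,(e_1\otimes e_1-e_2\otimes e_2)+\sin\vartheta\,(e_1\otimes e_2+e_2\otimes e_1).
\]
Define $\alpha,\beta$ by $\beta\pm\alpha|\xi|=a_y\sqrt{1\pm|\xi|}$, and by zero where $a_y=0$. Then $\alpha^2|\xi|^2+\beta^2=2\alpha\beta=a_y^2$. For large $N$ set
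\[
W_N(z)=z+\big(2N^{-1}\alpha\,\Pi(Nx^n),\ \beta\,\Pi'(Nx^n)\big).
\]
Expand $\Phi(W_N(z))$ in powers of $N$. The terms of order $N$ vanish by \eqref{symbol}, since $\Pi$ and $\Pi'$ are trace-free and annihilate $\xi$. The terms of order one contain at most two wave factors.

Those with two factors are the same as for constant $g,\alpha,\beta$ and $\sigma=0$. In that model the planes $\{x^n=\text{const}\}$ are flat and have constant area element, so $H=0$. Their second fundamental form is $\mathrm{II}=\alpha|\xi|\Pi'$, and $\beta\Pi'$ is tangential and exactly trace-free. Up to $O(N^{-1})$, the model thus has
\[
\mu=-\tfrac12\big(|\mathrm{II}|^2+|\beta\Pi'|^2\big)=-a_y^2,\qquad J=-\langle\mathrm{II},\beta\Pi'\rangle\,\xi/|\xi|=-a_y^2\xi .
\]
Therefore
\begin{equation}\label{expansion}
\Phi(W_N(z))=\Phi(z)-a_y^2(1,\xi)+O_N(z)+N^{-1}E_N(z),\qquad O_N(z)=\operatorname{Re}\big(e^{iNx^n}F(z)\big).
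\end{equation}
Here $F(z)$ is a smooth function of $(x,g,\partial g,\sigma)$. The term $E_N(z)$ is affine in $(\partial^2g,\partial\sigma)$, with coefficients that are smooth in $(x,g,\partial g,\sigma,N^{-1},e^{iNx^n})$. Both are supported in $K$.

Now add to $W_N(z)$ the corrector $\operatorname{Re}\big(e^{iNx^n}((iN)^{-2}h,(iN)^{-1}w)\big)$, where $(h,w)$ is independent of $z$ and solves $\mathfrak s_\xi(h,w)=-F(z_y)$ for the metric $g_y$. Then \eqref{expansion} keeps its form, and in addition $F(z_y)=0$. All added terms vanish if $a_y\equiv0$.

\emph{The exact solution.} We look for $z=z_y+P_yf$ with $f\in\cY^2$. Write $\Psi(z)=\Psi(z_y)+f+Q(f)$. The equation to be solved is
\begin{equation}\label{fixed}
f=-Q(f)-\big(O_N(z_y+P_yf)+N^{-1}E_N(z_y+P_yf),\ 0\big).
\end{equation}
On a small ball, $Q$ has a small Lipschitz constant. The map $E_N$ is bounded and Lipschitz there, uniformly in $N$. The Lipschitz constant of $O_N$ need not be small, so we change the norm.

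Let $|\cdot|_K$ be the $C^1\times C^0$ norm on $K$. Then
\[
\|O_N(z)-O_N(\tilde z)\|_{L^p_{-q-2}}\leq C_0|z-\tilde z|_K,\qquad\|F(z)-F(\tilde z)\|_{W^{1,p}}\leq C_0\|z-\tilde z\|_{\cX^2}.
\]
If $F_N$ is supported in $K$ and bounded in $W^{1,p}$, then $e^{iNx^n}F_N\rightharpoonup0$ in $L^p$. Moreover $P_y$ is compact for $|\cdot|_K$ and norm continuous in $y$. Hence there are $\epsilon_N\to0$, independent of $y$, with
\[
\big|P_y\big(O_N(z)-O_N(\tilde z),0\big)\big|_K\leq\epsilon_N\|z-\tilde z\|_{\cX^2}.
\]
In the equivalent norm $\|f\|_{\cY^2}+4C_0|P_yf|_K$, the term $O_N$ therefore has Lipschitz constant at most $\frac14$ for large $N$. So the right side of \eqref{fixed} is a uniform contraction on a small fixed ball, and its value at $0$ is $O(N^{-1})$.

We obtain solutions $f_y=O(N^{-1})$, continuous in $y$, with $f_y=0$ if $a_y\equiv0$. Put $z'_y=W_N(z_y+P_yf_y)$. The leading coefficients of $\Phi\circ W_N$ depend only on $x$ and $g$, and differ from those of $\Phi$ by $O(N^{-1})$. So Remark \ref{regularity} applies, and $z'_y$ is a family in $\cD_0$. Outside $K$ the equation does not involve $N$. The local estimates and interpolation show that $z'_y\to z_y$ in $\cX^3$ outside any neighborhood of $K$, uniformly in $y$.

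\emph{No trapped sets.} Suppose that $z_j:=z'_{y_j}\notin\cE$ for some $N=N_j\to\infty$ and $y_j\to y$. We verify the remaining hypothesis of Lemma \ref{open} for $z=z_y$ by Evans' perturbed test function method \cite{Ev}. On $K$ we have $z_j=z+(2N^{-1}\alpha\Pi,\beta\Pi')+o(1)$ in $C^1\times C^0$, where $\alpha,\beta,\Pi$ now belong to $z$.

Let $\theta_z[\phi](x)>0$ and $\nu=\nu_\phi$, and let $\xi^\top$ be the part of $\xi$ orthogonal to $\nu$. The wave changes the Christoffel symbols $\Gamma_{ij,l}$ by $\alpha(\xi_i\Pi'_{jl}+\xi_j\Pi'_{il}-\xi_l\Pi'_{ij})+o(1)$. Consequently it changes $\theta[\phi]$ by $e(x,Nx^n)+o(1)$, where
\[
e(x,\vartheta)=\big(\alpha\,\xi(\nu)-\beta\big)\,\Pi'(\vartheta)(\nu,\nu).
\]
Since $\Pi'$ annihilates $\xi$, we have $|e|\leq C|\xi^\top|^2$. For $\delta>0$ put
\[
\phi_j=\phi+N^{-2}\,\frac{|d\phi|\,e(x,Nx^n)}{|\xi^\top|^2+\delta}.
\]
Then $\phi_j\to\phi$ in $C^1$. As $\partial_\vartheta^2e=-e$, we get, uniformly near $x$,
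\[
\theta_{z_j}[\phi_j]=\theta_z[\phi]+e-\frac{|\xi^\top|^2e}{|\xi^\top|^2+\delta}+o(1)\geq\theta_z[\phi]-C\delta-o(1).
\]
For small $\delta$ and large $j$, this is positive on a fixed neighborhood of $x$. Lemma \ref{open} gives $z_j\in\cE$, a contradiction. So $z'_y\in\cE$ for all $y$ once $N$ is large.
\end{proof}

\subsection{Proof of Main Theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Let $D$ be the closed unit ball in $\R^\ell$, $\ell\geq0$. Let $\gamma_y$, $y\in D$, be a family in $\cS(\Sigma)$, and let $z_y$, $y\in\partial D$, be a family in $\cM(M)$ with boundary metrics $\gamma_y$. We extend $z_y$ to such a family over $D$. The extension is modified several times and keeps its name. No step changes it on $\partial D$.

\emph{Step 1: the horizon.} Extend by $z_{ty}=tz_y+(1-t)(g_E,0)$ for $y\in\partial D$; if $\ell=0$, take $(g_E,0)$. Both ends of each segment are vacuum far out, so $|\Phi(z_y)|\leq Cr^{-2-2q}$. We make three changes near $\Sigma$.

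First write $\gamma_y=g_y(B_y\cdot,B_y\cdot)$ with $B_y$ positive and self-adjoint on $T\Sigma$. Extend $B_y$ by the identity in the normal direction, and interpolate linearly to the identity across a collar. Replace $g_y$ by $g_y(B_y\cdot,B_y\cdot)$.

Next change $\sigma_y$ so that $(\chi,X)$ becomes $\eta(y)(\chi^\circ,X)$. Here $\chi^\circ$ is the trace-free part, and $\eta:D\to[0,1]$ equals $1$ on $\partial D$ and is supported in the neighborhood of $\partial D$ where $(\gamma_y,\chi^\circ,X)$ is stable. Now $z_y\in\cD_0$, and by Lemma \ref{convex} all the triples are stable.

Finally, for $j=0$ and then $j=1$, write $\Phi(z_y)=\rho^jE$ near $\Sigma$ and solve $\mathfrak s_{d\rho}(h,w)=-E$. Add to $z_y$ a fixed cutoff times
\[
\Big(\frac{\rho^{j+2}h}{(j+1)(j+2)},\ \frac{\rho^{j+1}w}{j+1}\Big).
\]
This raises the order of vanishing of $\Phi(z_y)$ by one and does not change $(\gamma,\chi,X)$. Thus $\Phi(z_y)=O(\rho^2)$, and by \eqref{stab} the boundary is strictly stable for all $y$. By Lemma \ref{open}, $z_y\in\cE$ for $y$ in a closed neighborhood of $\partial D$.

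\emph{Step 2: dust.} Let $\mu_0=\rho e^{-r}$. Let $\eta_\delta:D\to[0,1]$ be $1$ for $|y|\geq1-\delta$ and $0$ for $|y|\leq1-2\delta$. As $\delta\to0$, the family
\[
T_y=\delta(1-|y|)(\mu_0,0)-\eta_\delta(y)\Phi(z_y)
\]
tends uniformly to zero. Apply Lemma \ref{correct} with a small $\delta$. The boundary remains strictly stable. For $|y|\geq1-\delta$, the new data lie in $\cE$ and satisfy $\Phi=\delta(1-|y|)(\mu_0,0)$. For $|y|\leq1-\delta$ the same identity holds up to $O(\rho^2)$ at $\Sigma$. So for all $|y|<1$ we have $\mu>2|J|$ on a fixed collar minus $\Sigma$.

Put $s_j=1-j\delta/5$. Apply Lemma \ref{shell} with $Y=\{|y|\leq s_1\}$ and $Y'=\{s_5\leq|y|\leq s_1\}$. Replace $z_y$ by $z_{y,t}$, where $t$ is a continuous function of $|y|$ that is $0$ at $s_1$ and $1$ on $[0,s_2]$.

\emph{Step 3: expansion.} Take $\rho_y$ and $\rho_0$ from (B2), with $\rho_0$ so small that $\{\rho_y\leq\rho_0\}$ lies in the collar of Step 2. Put
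\[
G_y=\{\rho_y\geq\rho_0/2,\ r\leq2R\},\qquad G'_y=\{\rho_y\geq\rho_0,\ r\leq3R/2\}.
\]
The sets $G_y'$ are connected. Choose $0<\epsilon<R/2$ so that the closed $g_E$-balls of radius $\epsilon$ centered in $G'_y$ are smooth and lie in $G_y$. Choose $L$ so large that, for $L$-expanding data on $G_y$, the boundaries of these balls and of $G_y$ have positive null expansion for both normals.

Apply Proposition \ref{peeling} over $\{s_5\leq|y|\leq s_2\}$ with $C=\bigcup_yG_y$. Replace $z_y$ there by $z_{y,t}$, where $t$ is now a continuous function of $|y|$ that is $0$ at $s_5$ and $s_2$, and $1$ on $[s_4,s_3]$.

Then apply Lemma \ref{layer} over $\{|y|\leq s_2\}$ to the domains $G_y$, with $\tau=0$ for $|y|\geq s_3$ and $\tau=1$ for $|y|\leq s_4$. Hypothesis (a) holds because $\theta[\rho_y]>0$ on the inner boundary of $G_y$, $\theta[-r]>0$ on the outer one, and $\mu>|J|$ on both. Hypothesis (b) concerns only $s_4\leq|y|\leq s_3$, where Proposition \ref{peeling} provides it.

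We claim that now $z_y\in\cE$ for all $y\in D$. For $|y|\geq s_5$ this has been preserved at every step. For $|y|\leq s_4$, the data are $L$-expanding on $G_y$. A trapped set $A\neq\Sigma$ would lie in $\{r<R\}$ and meet $G'_y$, by (B1) and (B2). Start with an $\epsilon$-ball centered on $\{r=3R/2\}$, and move its center within $G'_y$ until the ball first touches $A$. At the contact point, minus the distance to the center has a maximum on $A$ and has positive null expansion. This is impossible, and the claim follows.

The family also has the following properties.
\begin{itemize}
\item $\Phi(z_y)=0$ on $\Sigma$, and the boundary metric is $\gamma_y$.
\item For $|y|\geq s_1$, we have $\Phi(z_y)=\delta(1-|y|)(\mu_0,0)$.
\item For $|y|\leq s_1$, we have $\mu>|J|$ on $M\setminus\Sigma$, and $\mu>2|J|$ on $M\setminus\Sigma$ outside a fixed compact subset.
\end{itemize}

\emph{Step 4: vacuum.} On $M\setminus\Sigma$ put $v_y=J/\mu$, with $v_y=0$ for $|y|\geq s_1$. This is a family of $1$-forms with $\sup|v_y|<1$, the supremum being over $D\times(M\setminus\Sigma)$. Let $\eta$ be a standard cutoff that vanishes for $\rho\leq\epsilon'$ and for $r\geq2/\epsilon'$, and equals $1$ where $\rho\geq2\epsilon'$ and $r\leq1/\epsilon'$. Since $\Phi(z_y)$ vanishes on $\Sigma$, we have $(1-\eta^2)\Phi(z_y)\to0$ in $W^{1,p}_{-q-2}$ as $\epsilon'\to0$, uniformly in $y$. By Lemmas \ref{correct} and \ref{open}, we may pass to a nearby family in $\cE$ with
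\[
\Phi(z_y)=a_y^2(1,v_y),\qquad a_y=\eta\sqrt\mu,\qquad|v_y|_{g_y}<1,
\]
where $\mu$ is the density before this change. The $a_y$ form a family of smooth compactly supported functions, which vanish for $y\in\partial D$.

Near each point of $D\times\operatorname{supp}\eta$, choose a chart and $n+1$ nonzero constant covectors of length less than $1$ that span a simplex with $v_y$ in its interior. The barycentric coordinates of $v_y$ are smooth and positive. Using a finite partition of unity by squares, we obtain
\[
a_y^2(1,v_y)=\sum_ja_{j,y}^2\,(1,\xi_j).
\]
Each term is as in Lemma \ref{waves}, after a linear change of coordinates, and vanishes for $y\in\partial D$. Remove the terms one after another with that lemma. At each stage keep the metric so close to the previous one that $|\xi_j|<1$ persists on the remaining supports. The result is the required family in $\cM(M)$.

\emph{Step 5: conclusion.} We have shown that $\cM(M)\to\cS(\Sigma)$ has the right lifting property for every inclusion $\partial D\subset D$. It is therefore a Serre fibration and a weak homotopy equivalence, and its fibres are nonempty and weakly contractible.

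To remove the word ``weakly'', fix $z_0\in\cM(M)$ and its right inverse $P$. For $z\in\cD$ near $z_0$, there is a unique small $f(z)\in\cY^3$ with $\Psi(z+Pf(z))=0$. By Remark \ref{regularity} and Lemma \ref{open}, the map $z\mapsto z+Pf(z)$ is continuous with values in $\cM(M)$. It fixes points of $\cM(M)$ and preserves the boundary metric. So $\cM(M)$ and the fibres are locally retracts of open subsets of Fr\'echet spaces. Hence they are absolute neighborhood retracts, as is $\cS(\Sigma)$. A weak equivalence between such spaces is a homotopy equivalence \cite[Theorem 15]{Pal}. Lemma \ref{spectral} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Part (i) is immediate. The space $\cR^+(S^2)$ is contractible \cite{RS}, and for closed orientable $3$-manifolds $\cR^+$ is empty or contractible \cite{BK}. This gives (ii) and (iii). The flat data and the Schwarzschild exterior lie in $\cM$, as one sees by using coordinate spheres as barriers.

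For (iv), the space $\cR^+(S^d)$ has nontrivial homotopy groups for every $d\geq6$ \cite{BERW}. It is disconnected for $d\geq8$ with $d\equiv0,1\pmod8$ \cite{Hit}, and it has infinitely many components for $d\geq7$ with $d\equiv3\pmod4$ \cite{Carr}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Since $\cM(M)$ is contractible, the homotopy quotient is weakly equivalent to $B\mathcal G$. We use Hatcher's theorem \cite{Hat}: $\mathrm{Diff}_\partial(D^3)$ is contractible, and $\mathrm{Diff}(D^3)\simeq O(3)$.

Let $\mathcal C$ be the space of unordered collections of $N$ disjoint smooth closed balls inside the large ball. The diffeomorphisms of $\R^3$ supported in the large ball form a weakly contractible group. By isotopy extension, it acts transitively on $\mathcal C$ with local sections. So $\mathcal C\simeq B\mathcal H$, where $\mathcal H$ is the stabilizer. Diffeomorphisms of $S^2$ extend over $D^3$, so restriction $\mathcal H\to\mathcal G$ is a surjective fibration, and its kernel is weakly contractible. Thus $B\mathcal G\simeq\mathcal C$.

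Finally, $\mathcal C$ is the space of embeddings of $N$ discs modulo $\mathrm{Diff}(D^3)^N\rtimes S_N$. Up to weak equivalence, this is the space of framed configurations modulo $O(3)^N\rtimes S_N$, which is the unordered configuration space.
\end{proof}

\begin{proof}[Proof of Proposition \ref{classical}]
One inclusion follows from Lemma \ref{open}. For the other, suppose that $\Sigma$ is outermost for all data in $\cD_0$ near $z$.

Subtracting $\epsilon\operatorname{dist}(\cdot,\Sigma)\,g$ from $\sigma$ near $\Sigma$ lowers $\mathcal L$ by $(n-1)\epsilon$. If a component of $\Sigma$ were not strictly stable, its principal eigenvalue would become negative. Pushing it along the principal eigenfunction would then give another enclosing hypersurface with $\theta\leq0$. So $\Sigma$ is strictly stable.

Since $\mathcal L^{-1}1>0$, the implicit function theorem gives a foliation of a collar by hypersurfaces $\Sigma_\epsilon$, $\epsilon\geq0$, with $\theta_z(\Sigma_\epsilon)=(n-1)\epsilon$. Take $r_0$ as in (B1), and a compactly supported $\eta$ equal to $1$ on $\{r\leq r_0\}$. Put $z_\epsilon=(g,\sigma-\epsilon\eta g)$. Pulling $z_\epsilon$ back from the region outside $\Sigma_\epsilon$, by diffeomorphisms that tend to the identity, gives data in $\cD_0$ that tend to $z$. So $\Sigma_\epsilon$ is outermost for $z_\epsilon$ when $\epsilon$ is small.

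Suppose that $A\neq\Sigma$ is trapped for $z$. If a hypersurface $S\subset\{r\leq r_0\}$ encloses $A$ and is disjoint from it, then at a point of $S$ nearest to $A$,
\begin{equation}\label{riccati}
\theta_z(S)\leq C\operatorname{dist}(S,A),
\end{equation}
with $C$ independent of $S$. To see this, bend $S$ slightly outward around that point, so that its parallel hypersurfaces are smooth along the whole shortest geodesic to $A$. The last of them touches $A$ from outside, so it has $\theta\leq0$ there. By the Riccati equation, $\theta$ decreases at a bounded rate as one moves inward. This proves \eqref{riccati}.

We now use the existence theorem of Andersson--Metzger and Eichmair \cite{AM,Ei}: for $n\leq7$, between an inner boundary with $\theta<0$ and an outer boundary with $\theta>0$ there is a smooth separating hypersurface with $\theta=0$. Take $\{r=r_0\}$ as the outer boundary. As the inner one, take the boundary of a smooth neighborhood of $A$ that lies within distance $\delta<(n-1)\epsilon/C$ of $A$. Use the data $(g,\sigma-(\epsilon\eta+f)g)$, where $f\geq0$ is supported within distance $\delta$ of $A$ and is large on the inner boundary.

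We obtain a hypersurface $S$ enclosing $A$ with $\theta_z(S)=(n-1)(\epsilon+f)$. By \eqref{riccati}, $S$ misses the support of $f$, so $\theta_{z_\epsilon}(S)=0$. Comparison with the leaves $\Sigma_{\epsilon'}$, $\epsilon'<\epsilon$, shows that $S$ lies on or outside $\Sigma_\epsilon$. For small $\epsilon$, the set $A$ has a point outside $\Sigma_\epsilon$, so $S\neq\Sigma_\epsilon$. This contradicts the fact that $\Sigma_\epsilon$ is outermost.
\end{proof}

\end{document}
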